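\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gg}{\widehat{\Gamma}}
\newcommand{\iu}{\mathtt{i}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\trdeg}{tr.deg}
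\DeclareMathOperator{\lcm}{lcm}

\title[Galois groups of quantum connections]
{Differential Galois groups of quantum connections of Fano manifolds: a quantum Satake principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the differential Galois group of the quantum connection of every Fano manifold with semisimple small quantum cohomology. It is the smallest algebraic group whose Lie algebra contains the quantum multiplication by $c_1$ and the grading operator. It contains the Lefschetz $SL_2$, and it is reductive when the K\"ahler parameter is real. For a very general parameter it is generated by the grading, the divisors and the two-point Gromov--Witten correspondences. This extends the quantum Satake principle beyond homogeneous spaces. Using the Gamma class, we deduce that for a toric Fano $n$-fold the transcendence degree of the exponential periods of the mirror differs from the dimension of this group by at most $\lfloor (n+3)/2\rfloor+b_2$.
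\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quantum Satake principle}
Let $F$ be a Fano manifold of dimension $n$ and put $H=H^{\rm even}(F;\C)$. A class $\tau\in H^2(F;\C)$ defines the small quantum product $\star_\tau$ and the \emph{quantum connection}
\begin{equation}\label{eq:conn}
\nabla^\tau_{z\partial_z}=z\frac{\partial}{\partial z}-\frac1z U_\tau+\mu,
\qquad U_\tau=(c_1(F)\star_\tau),
\end{equation}
where $\mu$ acts on $H^{2p}(F)$ by $p-\frac n2$. The Gamma conjectures of Galkin, Golyshev and Iritani \cite{GGI} describe the asymptotics of its solutions at $z=0$ in terms of the Gamma class $\Gg_F$.

Their proof for Grassmannians rests on a symmetry. The cohomology of $G(r,N)$ is a representation of $GL_N$, and $U_\tau$ acts through the Lie algebra. This is the \emph{quantum Satake principle} of Golyshev and Manivel \cite{GM}. It holds for minuscule varieties, where the group is supplied by Langlands duality.

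A general Fano manifold has no Langlands dual group. It does have the differential Galois group $\Gal(\nabla^\tau)\subset GL(H)$, which records all algebraic relations among the solutions of \eqref{eq:conn}. We compute this group whenever $\star_\tau$ is semisimple, and show that it behaves like a Satake group.

\subsection{The Galois group}
For endomorphisms $X_1,X_2,\dots$ of $H$, let $\langle X_1,X_2,\dots\rangle$ be the smallest algebraic subgroup of $GL(H)$ whose Lie algebra contains them. It is connected. Put
\[
G_\tau=\langle U_\tau,\mu\rangle .
\]
By the hard Lefschetz theorem, $\rho=(c_1(F)\cup)$ and $2\mu$ belong to an $\fsl_2$-triple. We call the resulting action on $H$ the \emph{Lefschetz $SL_2$}.

\begin{theorem}[Theorems \ref{thm:galois} and \ref{thm:reductive}]\label{thm:A}
Let $F$ be a Fano manifold and suppose that $\star_\tau$ is semisimple. Then $\Gal(\nabla^\tau)=G_\tau$, and this group contains the image of the Lefschetz $SL_2$. If $\tau$ is real, it is reductive.
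\end{theorem}

The inclusion $\Gal(\nabla^\tau)\subset G_\tau$ holds for formal reasons. The opposite inclusion says that the solutions satisfy no hidden relations. It comes from a theorem of the fixed part (Theorem \ref{thm:fixed}): in any tensor construction on \eqref{eq:conn}, every subconnection is a \emph{constant} subspace.

For a non-zero effective curve class $d$, taken modulo torsion, define $K_d\in\End(H)$ by $(K_d\alpha,\beta)_F=\langle\alpha,\beta\rangle_{0,2,d}$. Here $(\cdot,\cdot)_F$ is the Poincar\'e pairing. We define the \emph{Satake group} of $F$ to be
\[
G_F=\big\langle\, \mu,\ (h\cup)\ \text{for } h\in H^2(F),\ K_d\ \text{for all } d\,\big\rangle .
\]

\begin{theorem}[Theorems \ref{thm:generic} and \ref{thm:satake}]
Suppose that the small quantum cohomology of $F$ is generically semisimple. Then $G_F$ is reductive, it equals $\Gal(\nabla^\tau)$ for very general $\tau$, and $\Lie G_F$ contains the N\'eron--Severi Lie algebra of $F$. If the small quantum cohomology is also generated by divisors at some semisimple point, then $H$ is an irreducible representation of $G_F$ all of whose weights have multiplicity one.
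\end{theorem}

For example, for the complete flag variety of a simple group, $G_F$ is the full special orthogonal or symplectic group of $H$ (Corollary \ref{cor:flag}).

\subsection{Gamma class and exponential periods}
Theorem \ref{thm:A} has an arithmetic consequence. Let $Y(z)$ be the matrix of asymptotically exponential flat sections of \eqref{eq:conn}, written in a rational basis of $H$. When $F$ is toric, the entries of $Y(1)$ are, up to the factor $(2\pi)^{-n/2}$, integrals $\int e^{-W}\omega$ over the Lefschetz thimbles of the mirror Laurent polynomial $W$ \cite{Iritani09}.

\begin{theorem}[Theorem \ref{thm:periods}]
Let $F$ be a toric Fano manifold of dimension $n$. Let $\tau\in H^2(F;\R)$ be a semisimple point such that $e^{\tau\cdot d}$ is algebraic for all $d\in H_2(F;\Z)$. Then
\[
\dim G_\tau-\left\lfloor\frac{n+3}{2}\right\rfloor-b_2(F)\ \le\ \trdeg_\Q\Q(Y(1))\ \le\ \dim G_\tau .
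\]
The term $b_2(F)$ can be omitted when $\tau=0$.
\end{theorem}

The error term counts the constants that occur in the Gamma basis. The main term can be as large as $(\dim H)^2$; see Proposition \ref{prop:sidon}.

\subsection{Earlier work and scope}
Gamma Conjecture II is known for Grassmannians \cite{GGI} and for del Pezzo surfaces \cite{HKLS}, among others. Its $K$-theoretic form for toric Fano manifolds \cite{Iritani09,GI} is used in \S\ref{sec:periods}. Gamma Conjecture I requires a modification in general \cite{GHIKLS}. The results and ideas closest to ours are the following.
\begin{itemize}
\item Katz \cite{Katz} computed the Galois groups of the Kloosterman equations, which are the quantum differential equations of projective spaces. Frenkel and Gross \cite{FG} did the same for their rigid connections, which Lam and Templier \cite{LT} identified with the quantum connections of minuscule varieties.
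\item A system whose coefficients lie in the Lie algebra of its Galois group is said to be in \emph{reduced form}, after Kolchin and Kovacic. Aparicio-Monforte, Compoint and Weil \cite{ACW} characterized reduced forms by the constancy of their semi-invariants. Theorem \ref{thm:A} says that \eqref{eq:conn} is in reduced form, and we prove it by establishing that constancy.
\item The model for our statements is the theorem of the fixed part and the semisimplicity theorem for variations of Hodge structure \cite{Deligne,Schmid}. Our proof uses no Hodge metric on the connection. Iritani \cite{Iritani:tt} used the Hodge--Riemann relations of $F$ to construct such a metric near the large radius limit.
\item Combining the Siegel--Shidlovskii theorem with connection constants at infinity is an idea we know from Rivoal \cite{Rivoal} and Fischler--Rivoal \cite{FR}.
\end{itemize}

\begin{remark}
The central problem raised in \cite{GGI,KKP} is whether the Stokes structure of \eqref{eq:conn} is rational for the $\Gg$-integral structure on every Fano manifold. This paper falls short of that goal. We determine the algebraic group that carries the Stokes data, but we do not prove that the Stokes data are rational. We also need semisimplicity of the \emph{small} quantum product. This is stronger than generic semisimplicity of the big one, which is now known for all $G/P$ \cite{LLYZ}.
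\end{remark}

\subsection{Plan of the paper}
In \S\ref{sec:pairs} we isolate the two properties of the quantum connection that we use. In \S\ref{sec:fixed} we prove the theorem of the fixed part. In \S\ref{sec:galois} we compute the Galois groups. In \S\ref{sec:stokes} we draw consequences for Stokes matrices and for the Gamma class. In \S\ref{sec:periods} we treat the periods of toric Fano manifolds.

\section{Quantum connection and Lefschetz pairs}\label{sec:pairs}

\subsection{Quantum connection}
For $h\in H^2(F)$ the divisor axiom gives
\begin{equation}\label{eq:divisor}
(h\star_\tau)=(h\cup)+\sum_{d}(h\cdot d)\,e^{\tau\cdot d}K_d,
\qquad [\mu,K_d]=(1-c_1(F)\cdot d)K_d .
\end{equation}
Since $F$ is Fano, the sum is finite and $c_1(F)\cdot d\ge1$. The operator $U_\tau$ is self-adjoint for the Poincar\'e pairing, and $\mu$ is skew-adjoint.

The connection \eqref{eq:conn} commutes with $\nabla_\alpha=\partial_\alpha+z^{-1}(\alpha\star_\tau)$ for $\alpha\in H^2(F)$. The same holds for all $\alpha\in H$ on the formal neighbourhood of $\tau$ in $H$, if we extend $U_\tau$ as the multiplication by the Euler vector field \cite[\S2.2]{GGI}. In particular
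\begin{equation}\label{eq:flat}
\partial_\alpha U_\tau=(\alpha\star_\tau)+[(\alpha\star_\tau),\mu].
\end{equation}
Only first derivatives appear here, so no convergence assumption is needed.

\subsection{Lefschetz pairs}
\begin{definition}\label{def:pair}
A \emph{Lefschetz pair} on a finite-dimensional complex vector space $V$ is a pair of endomorphisms $(U,\mu)$ with the following properties.
\begin{itemize}
\item[(a)] We have $U=\sum_{k\ge0}U_k$ with $[\mu,U_k]=(1-k)U_k$, and $\rho=U_0$ and $2\mu$ belong to an $\fsl_2$-triple $(\rho,2\mu,\Lambda)$.
\item[(b)] The operator $U$ is diagonalizable, and $\mu=[U,B]$ for some $B\in\End(V)$.
\end{itemize}
Its connection is $\nabla=z\partial_z-z^{-1}U+\mu$, acting on $V(z)=V\otimes\C(z)$.
\end{definition}

We write $V_b$ for the $b$-eigenspace of $\mu$, where $b\in\frac12\Z$. By (a), the operator $\rho$ is injective on $V_b$ for $b<0$.

Both conditions pass to direct sums, duals, tensor products and exterior powers, with $U$, $\mu$, $\Lambda$ and $B$ acting by the Leibniz rule. These operations are compatible with the corresponding operations on connections.

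\begin{lemma}\label{lem:pair}
If $\star_\tau$ is semisimple, then $(U_\tau,\mu)$ is a Lefschetz pair on $H$.
\end{lemma}

\begin{proof}
Condition (a) follows from \eqref{eq:divisor} and the hard Lefschetz theorem for the ample class $c_1(F)$.

Condition (b) is contained in \cite[\S2.4]{GGI}, and we recall the argument. Let $\psi_1,\dots,\psi_N$ be the primitive idempotents and write $U_\tau\psi_i=u_i\psi_i$. They form an orthogonal basis, so the diagonal entries $\mu_{ii}$ of $\mu$ vanish. The idempotents lift to the first-order neighbourhood of $\tau$ in $H$, and they diagonalize the Euler multiplication there. Hence $\partial_\alpha U_\tau$ is the sum of a diagonal matrix and a commutator $[C_\alpha,U_\tau]$.

Take $\alpha=\psi_i$ in \eqref{eq:flat} and compare the $(i,j)$-entries for $j\ne i$. We obtain $\mu_{ij}=(u_j-u_i)(C_{\psi_i})_{ij}$. Thus $\mu_{ij}=0$ whenever $u_i=u_j$. We can therefore take $B_{ij}=\mu_{ij}/(u_i-u_j)$ when $u_i\neq u_j$, and $B_{ij}=0$ otherwise.
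\end{proof}

\section{Theorem of the fixed part}\label{sec:fixed}

In this section $(U,\mu)$ is any Lefschetz pair on $V$. A \emph{subconnection} is a $\C(z)$-subspace of $V(z)$ preserved by $\nabla$.

\subsection{Subconnections of rank one}
Condition (b) controls a subconnection at $z=0$, and condition (a) controls it at $z=\infty$. Together they leave no room for any dependence on $z$.

\begin{proposition}\label{prop:rankone}
Every subconnection of rank one is spanned by a constant vector $v\in V$ such that $\mu v=\rho v=\Lambda v=0$ and $Uv\in\C v$.
\end{proposition}

\begin{proof}
Choose a generator $v(z)=v_0+v_1z+\dots+v_mz^m$, with $v_m\ne0$, whose coordinates are polynomials without a common zero. In particular $v_0\ne0$. We have
\[
z^2v'(z)-Uv(z)+z\mu v(z)=f(z)v(z)
\]
for a rational function $f$. It has no finite pole, because $v(z)$ does not vanish. The left-hand side has degree at most $m+1$, so $f(z)=-c+az$ for some $a,c\in\C$. Put $v_j=0$ for $j<0$ and for $j>m$. The coefficient of $z^{j+1}$ gives
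\begin{equation}\label{eq:rec}
(j+\mu-a)v_j=(U-c)v_{j+1}\qquad (j\in\Z).
\end{equation}

We first show that $a=0$. For $j=-1$, equation \eqref{eq:rec} says that $Uv_0=cv_0$. By (b), we then have $\mu v_0=(U-c)Bv_0$. The equation for $j=0$ becomes
\[
av_0=(U-c)(Bv_0-v_1).
\]
So $av_0$ lies both in the kernel and in the image of the diagonalizable operator $U-c$. Hence $a=0$.

Next we show that $m=0$. Let $v_{j,b}$ be the component of $v_j$ in $V_b$, and put
\[
w=\max\{\,j+b : v_{j,b}\ne0\,\}.
\]
Consider the component of \eqref{eq:rec} in $V_{w-j}$. The operator $U_k$ contributes $U_kv_{j+1,\,w-j-1+k}$ to the right-hand side, and the scalar $c$ contributes $-cv_{j+1,\,w-j}$. By the definition of $w$, all these terms vanish except the one with $k=0$. Therefore
\begin{equation}\label{eq:top}
w\,v_{j,\,w-j}=\rho\,v_{j+1,\,w-j-1}\qquad(j\in\Z).
\end{equation}
Taking the largest $j$ with $v_{j,w-j}\neq0$, we find $w=0$. Then \eqref{eq:top} says that $\rho v_{j,-j}=0$ for every $j$.

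Equation \eqref{eq:rec} for $j=m$ gives $v_m\in V_{-m}$. Thus $v_m=v_{m,-m}$ is a non-zero vector of $V_{-m}$ killed by $\rho$. By (a), this forces $m=0$.

The generator is now the constant vector $v=v_0$, with $Uv=cv$ and $\mu v=\rho v=0$. A highest weight vector of weight zero in a finite-dimensional $\fsl_2$-module is invariant, so $\Lambda v=0$.
\end{proof}

\begin{corollary}\label{cor:elementary}
Let $f\in V(z)$ and $c\in\C$. If $e^{-c/z}f(z)$ is flat, then $f$ is a constant vector, with $Uf=cf$ and $\mu f=0$.
\end{corollary}

\begin{proof}
We may assume that $f\ne0$. Then $f$ spans a subconnection, so $f=g(z)v$ with $g$ rational, $\mu v=0$ and $Uv=c'v$. The flat sections of this line are the constant multiples of $e^{-c'/z}v$. Hence $g$ is a constant multiple of $e^{(c-c')/z}$. Since $g$ is rational, $c=c'$.
\end{proof}

\subsection{Subconnections of arbitrary rank}
\begin{theorem}\label{thm:fixed}
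The subconnections of $V(z)$ are exactly the subspaces $W(z)$, where $W\subset V$ is preserved by $U$ and $\mu$. Every such $W$ is an $\fsl_2$-submodule of $V$.
\end{theorem}

\begin{proof}
Let $M$ be a subconnection of rank $r$. By Proposition \ref{prop:rankone} applied to $\wedge^rV$, the line $\wedge^rM$ is spanned by a constant $SL_2$-invariant vector $v$. Since $M=\{x\in V(z): x\wedge v=0\}$, we have $M=W(z)$ with $W=\{x\in V:x\wedge v=0\}$. This subspace is preserved by $SL_2$.

For a constant vector $x$ we have $\nabla x=-z^{-1}Ux+\mu x$. So a subspace of the form $W(z)$ is a subconnection if and only if $U$ and $\mu$ preserve $W$.
\end{proof}

\begin{remark}
Condition (a) alone is not enough. If $U=\rho\neq0$, the top eigenspace of $\mu$ gives a subconnection that is not an $\fsl_2$-submodule. An extension of Theorem \ref{thm:fixed} to all Fano manifolds would therefore have to include a non-vanishing theorem for Gromov--Witten invariants.
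\end{remark}

\section{The Galois group}\label{sec:galois}

\subsection{Galois group at a semisimple point}
By a \emph{tensor construction} we mean a finite direct sum of spaces $H^{\otimes a}\otimes(H^*)^{\otimes b}$. We use three standard facts.
\begin{itemize}
\item By Chevalley's theorem \cite[\S5]{Borel}, every algebraic subgroup $G\subset GL(H)$ is the stabilizer of a line in a tensor construction. So an element of $GL(H)$ lies in $G$ as soon as it preserves every $G$-stable line in every tensor construction.
\item A subspace of a tensor construction is stable under $\langle X_1,X_2,\dots\rangle$ if and only if it is preserved by all the $X_i$.
\item Regard $\Gal(\nabla^\tau)$, the Galois group over $\C(z)$, as acting on the fibre $H$ at $z=1$. Then its stable subspaces in a tensor construction are the fibres of the subconnections \cite[Chapter 2]{vdPS}.
\end{itemize}

\begin{theorem}\label{thm:galois}
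If $\star_\tau$ is semisimple, then $\Gal(\nabla^\tau)=G_\tau$. This group contains the image of the Lefschetz $SL_2$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:pair}, every tensor construction carries a Lefschetz pair. By Theorem \ref{thm:fixed}, the two groups have the same stable lines, and these lines are preserved by $SL_2$. Chevalley's theorem gives both assertions.
\end{proof}

\subsection{Reductivity}
\begin{theorem}\label{thm:reductive}
If $\tau\in H^2(F;\R)$ and $\star_\tau$ is semisimple, then $\nabla^\tau$ is completely reducible and $G_\tau$ is reductive.
\end{theorem}

\begin{proof}
We first recall from \cite{BM} that every class in $H^{2p}(F)$ has type $(p,p)$. Gromov--Witten correspondences are algebraic, and $\tau$ has type $(1,1)$. So the circle that acts on $H^{p,q}$ by $\lambda^{p-q}$ acts by automorphisms of the algebra $(H,\star_\tau)$. A connected group fixes each primitive idempotent, so this action is trivial.

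Let $W\subset H$ be preserved by $U_\tau$ and $\mu$. These operators are real, so they preserve $\overline W$. They are self-adjoint and skew-adjoint respectively, so they also preserve the Poincar\'e orthogonal $\overline W^\perp$. By Theorem \ref{thm:fixed}, the intersection $W\cap\overline W^\perp$ is an $\fsl_2$-submodule.

Suppose that this intersection is non-zero. Then it contains a non-zero primitive class $\alpha\in H^{p,p}$ with $2p\le n$. Since $\rho^{n-2p}\overline\alpha\in\overline W$, we have
\[
\int_F\alpha\cup\overline\alpha\cup c_1(F)^{n-2p}=0 .
\]
This contradicts the Hodge--Riemann relations. Counting dimensions, we get $H=W\oplus\overline W^\perp$. Thus the faithful representation $H$ of $G_\tau$ is completely reducible, and $G_\tau$ is reductive.
\end{proof}

\subsection{Varying the K\"ahler parameter}
Call $\omega\in H^2(F)$ a \emph{Lefschetz class} if $(\omega\cup)$ and $2\mu$ belong to an $\fsl_2$-triple. The \emph{N\'eron--Severi Lie algebra} of Looijenga and Lunts \cite{LL} is generated by all these triples.

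\begin{theorem}\label{thm:generic}
Suppose that $\star_\tau$ is semisimple for some $\tau\in H^2(F;\C)$.
\begin{enumerate}
\item We have $G_\tau=G_F$ for all $\tau$ outside a countable union of proper analytic subsets.
\item The group $G_F$ is reductive, and $\Lie G_F$ contains the N\'eron--Severi Lie algebra.
\item The derived groups of $G_\tau$ and $G_F$ coincide when $e^\tau$ lies in a certain non-empty Zariski open subset of the torus $H^2(F;\Z)\otimes\C^\times$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The inclusion $G_\tau\subset G_F$ follows from \eqref{eq:divisor}. For the converse, fix a tensor construction $V$ and put
\[
E_\tau=\{v\in V:\ \mu\,U_\tau^{\,j}v=0\ \text{ for } 0\le j<\dim V\}.
\]
This is the largest $U_\tau$-stable subspace of $\ker\mu$. At a semisimple point, Proposition \ref{prop:rankone} shows that the $G_\tau$-stable lines in $V$ are the eigenlines of $U_\tau$ in $E_\tau$.

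Outside a proper analytic subset $Z_V$ of $H^2(F;\C)$, the product $\star_\tau$ is semisimple, and both $\dim E_\tau$ and the number of distinct eigenvalues of $U_\tau$ on $E_\tau$ take their generic values. Near a point $\tau_0\notin Z_V$, each eigenvalue $c(\tau)$ is holomorphic, and its eigenspaces $E_{\tau,c}\subset E_\tau$ form a holomorphic vector bundle.

Let $v(\tau)$ be a local section of this bundle. Then $e^{-c/z}v$ is flat in the $z$-direction. Hence so is
\[
\nabla_h\big(e^{-c/z}v\big)=e^{-c/z}\Big(\partial_hv+\frac1z\big(h\star_\tau v-(\partial_hc)v\big)\Big),
\qquad h\in H^2(F).
\]
Here $(h\star_\tau)$ acts on $V$ by the Leibniz rule. Corollary \ref{cor:elementary} gives
\[
h\star_\tau v=(\partial_hc)\,v,\qquad \partial_hv\in E_{\tau,c}.
\]
Thus $E_{\tau,c}$ does not depend on $\tau$ near $\tau_0$, and every $(h\star_\tau)$ acts on it by a scalar.

The functions $1$ and $e^{\tau\cdot d}$ are linearly independent. By \eqref{eq:divisor}, the operators $(h\cup)$ and $K_d$ therefore act on $E_{\tau_0,c}$ by scalars. So every $G_{\tau_0}$-stable line in $V$ is $G_F$-stable. There are countably many tensor constructions, and Chevalley's theorem proves (1).

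(2) A proper complex analytic subset meets $H^2(F;\R)$ in a set of measure zero. By (1), we can therefore find a real semisimple point $\tau$ with $G_F=G_\tau$. This group is reductive by Theorem \ref{thm:reductive}.

A $G_F$-stable line in a tensor construction is killed by $\mu$, by Proposition \ref{prop:rankone}. It is also killed by the nilpotent operator $(\omega\cup)$. If $\omega$ is a Lefschetz class, the line is then fixed by the corresponding $SL_2$. By Chevalley's theorem, this $SL_2$ maps into $G_F$.

(3) Let $\mathfrak l_\tau$ be the Lie algebra generated by $U_\tau$ and $\mu$. The derived algebra of $\Lie G_\tau$ is $[\mathfrak l_\tau,\mathfrak l_\tau]$ by \cite[\S7]{Borel}. Its dimension is lower semicontinuous in $e^\tau$ for the Zariski topology. It is at most $\dim[G_F,G_F]$, and by (1) it attains this value.
\end{proof}

\subsection{Quantum Satake principle}
For a minuscule variety, the cohomology is a minuscule representation of the Langlands dual group, and the divisor acts by a semisimple element of the Lie algebra. The following theorem gives a similar structure without any group action on $F$.

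\begin{theorem}\label{thm:satake}
Suppose that, for some $\tau\in H^2(F;\C)$, the algebra $(H,\star_\tau)$ is semisimple and generated by $H^2(F)$. Then $H$ is an irreducible representation of the reductive group $G_F$. The operators $(h\star_\tau)$, $h\in H^2(F)$, lie in a Cartan subalgebra of $\Lie G_F$, and the weight spaces of this subalgebra are the lines spanned by the primitive idempotents.
\end{theorem}

\begin{proof}
Let $H=W\oplus W'$ be a decomposition into $G_F$-submodules. Both summands are preserved by all $(h\star_\tau)$, so they are ideals. Both are graded and $H^0(F)$ is one-dimensional, so one of them contains $1$ and equals $H$. Since $G_F$ is reductive, $H$ is irreducible.

The operators $(h\star_\tau)$ are commuting semisimple elements of $\Lie G_F$, so they lie in a Cartan subalgebra. They generate the algebra $(H,\star_\tau)$, so their joint eigenspaces are the lines $\C\psi_i$. The Cartan subalgebra preserves these lines and acts on them by distinct weights.
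\end{proof}

Irreducible representations whose weights have multiplicity one were classified by Howe \cite[\S4.6]{Howe}. The minuscule representations are the main examples.

\subsection{Examples}
For projective spaces, Theorem \ref{thm:galois} describes the groups found by Katz \cite{Katz}. For $G(r,N)$, the pair $(U_0,\mu)$ is the $r$-th exterior power of a pair attached to $\PP^{N-1}$ \cite[\S6.2]{GGI}, so $G_0$ acts through this exterior power. In the next two cases the group is as large as the symmetries allow.

\begin{corollary}\label{cor:flag}
Let $F$ be the complete flag variety of a simple algebraic group. Put $\varphi(\alpha,\beta)=(-1)^p(\alpha,\beta)_F$ for $\alpha\in H^{2p}(F)$. For very general $\tau$, the group $\Gal(\nabla^\tau)$ is $SO(H,\varphi)$ if $n$ is even and $Sp(H,\varphi)$ if $n$ is odd.
\end{corollary}

\begin{proof}
The small quantum cohomology is generically semisimple by Kostant \cite{Kostant}. All the numbers $c_1(F)\cdot d$ are even. Hence $(h\cup)$ and $K_d$ are self-adjoint operators that change $p$ by an odd number, and so they are skew for $\varphi$. The operator $\mu$ is also skew for $\varphi$. Thus $G_F$ preserves $\varphi$.

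Looijenga and Lunts \cite[\S5]{LL} proved that the N\'eron--Severi Lie algebra of $F$ consists of all $\varphi$-skew endomorphisms of $H$. Now apply Theorems \ref{thm:galois} and \ref{thm:generic}.
\end{proof}

\begin{proposition}\label{prop:sidon}
Suppose that the eigenvalues $u_1,\dots,u_N$ of $U_\tau$ are simple, and that the differences $u_i-u_j$ with $i\ne j$ are pairwise distinct. Then $\Gal(\nabla^\tau)$ contains $SL(H)$.
\end{proposition}

\begin{proof}
The algebra $(H,\star_\tau)$ is semisimple. Form the graph on $\{1,\dots,N\}$ in which $i$ and $j$ are joined when $\mu_{ij}\ne0$. This condition is symmetric, because $\mu$ is skew-adjoint. The connected components give a decomposition of $H$ into graded ideals. One of these ideals contains $1$, so the graph is connected.

The Lie algebra of $G_\tau$ contains the components of $\mu$ in the eigenspaces of $\operatorname{ad}U_\tau$. By hypothesis, these are non-zero multiples of the matrix units attached to the oriented edges. They generate $\fsl(H)$.
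\end{proof}

\section{Stokes matrices and the Gamma class}\label{sec:stokes}

Throughout this section $\star_\tau$ is semisimple.

\subsection{The two fundamental solutions}
Write $U_\tau=\sum_kU_k$ as in Definition \ref{def:pair}, and put $t=z^{-1}$. As in \cite[\S2.3]{GGI}, there is a unique entire $GL(H)$-valued function $T_\tau(t)$ such that
\begin{equation}\label{eq:T}
t\frac{dT_\tau}{dt}=T_\tau\rho-\Big(\sum_kt^kU_k\Big)T_\tau,\qquad T_\tau(0)=\id .
\end{equation}
The matrix $z^{-\mu}T_\tau(t)z^\rho e^{-\tau}$ is a fundamental solution for $\nabla^\tau_{z\partial_z}$ and for the $\nabla_h$, $h\in H^2(F)$.

Let $\Psi\colon\C^N\to H$ be the matrix of normalized idempotents $\Psi_i=\psi_i/\sqrt{(\psi_i,\psi_i)_F}$, and fix an admissible phase $\phi$. By \cite[\S2.5]{GGI} and \cite[\S8]{BTL}, there is a unique fundamental solution $Y(z)\colon\C^N\to H$ such that
\begin{equation}\label{eq:Y}
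Y(z)\Psi^{-1}e^{U_\tau/z}\longrightarrow\id
\end{equation}
as $z\to0$ in a sector of angle greater than $\pi$ bisected by $\phi$. For fixed $\tau$ this uses only Lemma \ref{lem:pair}. We continue $Y$ analytically to $\arg z=0$. The \emph{asymptotic basis} $A=(A_1,\dots,A_N)$ is then defined by
\begin{equation}\label{eq:A}
Y(z)=(2\pi)^{-n/2}z^{-\mu}T_\tau(t)z^\rho e^{-\tau}A .
\end{equation}

\begin{proposition}\label{prop:values}
The functions $T_\tau(t)$ and $Y(z)\Psi^{-1}$ take values in $G_\tau$.
\end{proposition}

\begin{proof}
Let $\C v$ be a $G_\tau$-stable line in a tensor construction. By Proposition \ref{prop:rankone}, we have $\mu v=0$ and $U_\tau v=cv$ for some $c$. Hence $U_1v=cv$, and $U_kv=0$ for $k\ne1$. It suffices to show that both functions preserve $\C v$.

The series $T_\tau(t)v$ and $e^{-ct}v$ both solve $t\,y'=-(\sum_kt^kU_k)y$ with $y(0)=v$. This initial value problem has at most one power series solution, because $m+\rho$ is invertible for $m\ge1$. So $T_\tau(t)v=e^{-ct}v$.

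Write the flat section $e^{-c/z}v$ as $Y(z)\Psi^{-1}x$ with $x$ constant. By \eqref{eq:Y}, the vector $e^{-(U_\tau-c)/z}x$ tends to $v$ in the sector. For $u\ne c$, the function $e^{-(u-c)/z}$ is unbounded along some ray of the sector. Hence $x$ lies in the $c$-eigenspace, and $x=v$.
\end{proof}

In particular, the Stokes matrices lie in $\Psi^{-1}G_\tau\Psi$. At $\tau=0$, a single element of $G_0$ carries the basis $\{\Psi_i\}$ to the basis $\{(2\pi)^{-n/2}A_i\}$. Gamma Conjecture II predicts that $A_i=\Gg_F\Ch(E_i)$ for an exceptional collection $\{E_i\}$.

\subsection{Rigidity}
In general, Stokes data determine a connection only up to a gauge transformation that depends on $z$. For Fano manifolds this ambiguity disappears.

\begin{theorem}
Let $F$ and $F'$ be Fano manifolds with semisimple products $\star_\tau$ and $\star_{\tau'}$. Suppose that they have the same eigenvalues $u_1,\dots,u_N$, and the same Stokes matrices for some admissible phase. Then the isometry $\Psi'\Psi^{-1}\colon H\to H'$ intertwines the grading operators. Consequently it intertwines each homogeneous component of $U_\tau$ with that of $U_{\tau'}$.
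\end{theorem}

\begin{proof}
Form $Y'(z)Y(z)^{-1}$ on the given sector and on the opposite sector. Since the Stokes matrices agree, these two functions glue to a horizontal section $g(z)$ of $\Hom(H,H')$ over $\C^\times$. It tends to $\Psi'\Psi^{-1}$ at $z=0$. It has moderate growth at the regular singular point $z=\infty$. Hence it is a polynomial.

The space $\Hom(H,H')$ carries a Lefschetz pair. By Corollary \ref{cor:elementary} with $c=0$, the section $g$ is constant and intertwines both $U$ and $\mu$.
\end{proof}

\subsection{Pl\"ucker relations for the Gamma class}
In \cite[\S6.6]{GGI} the Gamma class of a Grassmannian turns out to be a decomposable vector in $\wedge^r\C^N$. We explain what replaces this in general.

\begin{proposition}
Suppose that $\star_0$ is semisimple and that $F$ satisfies Property $\mathcal O$. Then the orbit $G_0\cdot[1]\subset\PP(H)$ is a flag variety of $G_0$, and it contains the principal asymptotic class $[A_F]$. In particular, if $F$ satisfies Gamma Conjecture I, then $\Gg_F\otimes\Gg_F$ lies in the $G_0$-submodule of $H\otimes H$ generated by $1\otimes1$.
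\end{proposition}

\begin{proof}
The group $G_0$ is reductive, and $2\mu$ is the derivative of one of its cocharacters. The parabolic subgroup on whose Lie algebra $\operatorname{ad}\mu$ is non-positive preserves the line $H^0(F)$. So the orbit of $[1]$ is a flag variety, and in particular it is closed.

The $J$-function is $J(t)=t^\rho T_0(t)^{-1}1$. By Proposition \ref{prop:values}, the point $[J(t)]$ lies in this orbit. Under Property $\mathcal O$, it converges to $[A_F]$ as $t\to+\infty$ \cite[\S3.6]{GGI}, \cite[Proposition 3.8]{GI}.
\end{proof}

\section{Periods of toric Fano manifolds}\label{sec:periods}

\subsection{Statement}
Let $F$ be a toric Fano manifold of dimension $n$. Its small quantum cohomology is generically semisimple \cite{OT}. So there are semisimple points $\tau\in H^2(F;\R)$ for which all the $e^{\tau\cdot d}$ are algebraic, and we fix one. We write matrices in a rational basis of $H$. Let $\ell(\tau)\le b_2(F)$ be the transcendence degree of the field generated by the coordinates of $\tau$.

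\begin{theorem}\label{thm:periods}
We have $\trdeg_\Q\Q(T_\tau(1))=\dim G_\tau$ and
\[
\dim G_\tau-\left\lfloor\frac{n+3}2\right\rfloor-\ell(\tau)\ \le\ \trdeg_\Q\Q(Y(1))\ \le\ \dim G_\tau .
\]
\end{theorem}

Recall that an \emph{$E$-function} is a series $\sum_ma_mt^m/m!$ with algebraic coefficients that satisfies a linear differential equation over $\overline\Q(t)$ and the following \emph{growth conditions}. For some constant $C$, all conjugates of $a_m$ have absolute value at most $C^{m+1}$, and $a_0,\dots,a_m$ have a common denominator at most $C^{m+1}$. We use three known results.

\begin{itemize}
\item \emph{Shidlovskii's theorem} \cite[Chapter 4]{Shid}. Suppose that a vector of $E$-functions satisfies a first-order linear system over $\overline\Q(t)$ with no pole at $t=1$. Then the transcendence degree over $\Q$ of their values at $t=1$ equals the transcendence degree of the functions over $\C(t)$.

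\item \emph{Givental's mirror theorem} \cite{Givental}. Let $D_1,\dots,D_M$ be the classes of the toric divisors. Then
\begin{equation}\label{eq:I}
T_\tau(t)^{-1}1=\sum_{d}e^{\tau\cdot d}\,t^{c_1(F)\cdot d}I_d,
\qquad
I_d=\prod_{i=1}^M\frac{\prod_{k\le0}(D_i+k)}{\prod_{k\le D_i\cdot d}(D_i+k)},
\end{equation}
where $d$ runs over the effective classes.

\item \emph{The $K$-theoretic Gamma Conjecture II for toric Fano manifolds} \cite{Iritani09}, \cite[Theorem 6.4]{GI}. There are classes $E_i\in K(F)$ such that $A_i=\Gg_F\Ch(E_i)$.
\end{itemize}

\subsection{Functional independence}
The next lemma holds for any Fano manifold at a real semisimple point.

\begin{lemma}\label{lem:functional}
The field $K$ generated over $\C(t)$ by the entries of $T_\tau(t)$ has transcendence degree $\dim G_\tau$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:values} gives the upper bound. Let $L$ be the Picard--Vessiot field of $\nabla^\tau$, generated over $\C(z)$ by the entries of $z^{-\mu}T_\tau z^\rho$. By Theorem \ref{thm:galois}, its transcendence degree over $\C(z)$ is $\dim G_\tau$. Consider the Picard--Vessiot extension
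\[
L'=L(z^{1/2},\log z)=K(z^{1/2},\log z)
\]
of $\C(z)$. Its Galois group maps onto $G_\tau$. It also maps onto the additive group, which is the Galois group of $\C(z,\log z)$.

If $L'/L$ were algebraic, the first map would have finite kernel. The Galois group of $L'$ would then be reductive by Theorem \ref{thm:reductive}, and could not map onto the additive group. So $L'$ has transcendence degree $\dim G_\tau+1$, and $K$ has transcendence degree at least $\dim G_\tau$.
\end{proof}

\subsection{$E$-functions}
\begin{lemma}\label{lem:E}
The entries of $T_\tau(t)^{-1}$ are $E$-functions.
\end{lemma}

\begin{proof}
By \eqref{eq:T}, they satisfy a linear system over $\overline\Q(t)$ whose only finite pole is $t=0$. It remains to check the growth conditions. These are preserved by $\overline\Q[t]$-linear combinations.

We first reduce to derivatives of \eqref{eq:I}. Put $P=e^\tau T_\tau^{-1}$. Flatness in the $\tau$-direction gives
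\[
\partial_hP=P\Big((h\cup)+\sum_d(h\cdot d)e^{\tau\cdot d}t^{c_1(F)\cdot d}K_d\Big).
\]
For $h_1,\dots,h_k\in H^2(F;\Q)$, it follows that
\[
\partial_{h_1}\cdots\partial_{h_k}(P1)=P\,(h_1\cdots h_k+R),
\]
where $R$ has cohomological degree less than $2k$ and coefficients in $\overline\Q[t]$. The ring $H$ is generated by divisors. By induction on the degree, each column of $T_\tau^{-1}$ is therefore a $\overline\Q[t]$-linear combination of series
\[
\sum_d e^{\tau\cdot d}\,t^{c_1(F)\cdot d}\,I_d\prod_{j=1}^k(h_j+h_j\cdot d).
\]

Let $m=c_1(F)\cdot d\ge1$ and $e_i=D_i\cdot d$, so that $\sum_ie_i=m$. Since $c_1(F)$ is ample, there is an integer $C_0\ge1$ such that $|e_i|\le C_0m$ for all effective $d$. So the number of classes $d$ with a given $m$ grows polynomially. The conjugates and the denominators of the numbers $e^{\tau\cdot d}$ grow at most exponentially in $m$. Thus it suffices to estimate $m!\,I_d$.

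Put $\lambda=\lcm(1,\dots,C_0m)$, which grows exponentially in $m$. We have
\[
m!\,I_d=\pm\,r_d\prod_{e_i<0}\frac{D_i}{|e_i|}\prod_{k=1}^{|e_i|-1}\Big(1-\frac{D_i}k\Big)\ \prod_{e_i>0}\prod_{k=1}^{e_i}\Big(1+\frac{D_i}k\Big)^{-1},
\qquad
r_d=\frac{m!\prod_{e_i<0}|e_i|!}{\prod_{e_i>0}e_i!}.
\]
In an integral basis of $H$, the product of the factors after $r_d$ has coefficients of polynomial size, with denominators dividing $\lambda^{n}$.

The number $r_d$ is a ratio of two multinomial coefficients with the same upper index $s=\sum_{e_i>0}e_i\le MC_0m$. Hence $r_d\le M^s$. Its valuation at a prime $p$ is the sum, over the powers $q=p,p^2,\dots$, of
\[
\Big\lfloor\frac mq\Big\rfloor+\sum_{e_i<0}\Big\lfloor\frac{|e_i|}q\Big\rfloor-\sum_{e_i>0}\Big\lfloor\frac{e_i}q\Big\rfloor .
\]
Each term is at least $-(M+1)$, and it vanishes when $q>C_0m$. So the denominator of $r_d$ divides $\lambda^{M+1}$. This proves the growth conditions.
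\end{proof}

\subsection{Proof of Theorem \ref{thm:periods}}
The matrices $T_\tau$ and $T_\tau^{-1}$ generate the same field. Lemmas \ref{lem:functional} and \ref{lem:E}, together with Shidlovskii's theorem, give
\[
\trdeg_\Q\Q(T_\tau(1))=\dim G_\tau .
\]

The operators $U_\tau$ and $\mu$, and the matrix $\Psi$, have algebraic entries. So the variety $G_\tau\Psi$ is defined over $\overline\Q$. It contains $Y(1)$ by Proposition \ref{prop:values}. This gives the upper bound for $Y(1)$.

For the lower bound, set $z=1$ in \eqref{eq:A}. We get
\[
T_\tau(1)=(2\pi)^{n/2}\,Y(1)\,A^{-1}e^{\tau}.
\]
The columns of $A$ are the classes $\Gg_F\Ch(E_i)$. Their coordinates are rational polynomials in $\pi\iu$, Euler's constant, and the values $\zeta(k)$ with $k$ odd and $3\le k\le n$. The number of these constants is
\[
2+\left\lfloor\frac{n-1}{2}\right\rfloor=\left\lfloor\frac{n+3}{2}\right\rfloor .
\]
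Thus $T_\tau(1)$ is algebraic over the field obtained from $\Q(Y(1))$ by adjoining these constants and the coordinates of $\tau$. The lower bound follows. \qed

\end{document}
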